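# Positivity in Springer's representations

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Throughout, $G$ is an adjoint semisimple group over an algebraically closed field $k$ of any characteristic. We write $\mathfrak g$ for its Lie algebra, $\mathcal B$ for its flag variety, $W$ for its Weyl group and $w_0$ for the longest element of $W$. We treat two cases at once: unipotent elements of $G$ and nilpotent elements of $\mathfrak g$. In bad characteristic they have different Springer correspondences [L1].

Let $Z$ be the Steinberg variety of triples $(u,B,B')$, with $u$ unipotent (resp. nilpotent) and contained in both Borel subgroups (resp. in their Lie algebras). Its irreducible components $Z_w$ are indexed by $W$. By [KL], their classes form a basis of $\mathbf ZW$. Let $(\zeta_w)$ be the dual basis for the pairing in which $W$ is orthonormal, and put $\mu_w=w_0\zeta_{w_0w}$. Our main result (Theorem 2.3) is that
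$$\mu_x\mu_y\in\sum_{w\in W}\mathbf N\,\mu_w\qquad\text{for all }x,y\in W .$$
The structure constants are multiplicities in an explicit degeneration of the varieties $Z_w$. The proof is uniform in the type and in the characteristic.

This positivity is familiar for the Kazhdan–Lusztig basis, where it comes from the convolution of sheaves. Over $\mathbf C$ the two bases are related by the characteristic cycles of Schubert varieties [KT]. They differ in type $B_2$, and also in type $A$ [KS], [W], so the result does not follow from Kazhdan–Lusztig positivity. As far as we know, it is new even for $k=\mathbf C$.

**0.2.** The theorem has the following consequences.

(a) Every $\mu_w$ acts by a nonnegative matrix on the basis of irreducible components of every Springer fibre (3.4). For a simple reflection $s$ we have $\mu_s=1+s$, and this case is Hotta's formula [H].

(b) The two-sided cells of the basis $(\mu_w)$ are indexed by all unipotent classes (resp. nilpotent orbits), special or not. The sets $\mathfrak S_G$ and $\mathfrak S_{\mathfrak g}$, which Lusztig describes in [L1] by truncated induction, consist exactly of the Perron–Frobenius representations of these cells (3.3, 3.4). They therefore play for $(\mu_w)$ the role that special representations play for the Kazhdan–Lusztig basis [KM], [L2].

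(c) On the Springer representation attached to an orbit with trivial local system, the inverse Gram matrix of the component basis has nonnegative entries (3.5). For the subregular orbit in simply laced type, this is the nonnegativity of the inverse Cartan matrix.

(d) Over $\mathbf C$, every $\mu_w$ preserves effective Lagrangian cycles for any smooth $G$-variety. In particular it acts by a nonnegative matrix on the conormal varieties of the orbits of a symmetric subgroup on $\mathcal B$ (4.2).

In §5 we show that the basis for $\mathfrak g$ expands nonnegatively in the basis for $G$. The same argument identifies the map from unipotent classes to nilpotent orbits of [L1, 3.3] with passage to the tangent cone.

**0.3.** The degeneration in §2 is modelled on Brion's degeneration of the diagonal [B] and on the interpolation of Drinfeld and Gaitsgory [DG]. The closest earlier construction is the comultiplication of cycles on the affine Grassmannian in [Sc], [FKM]. The partition of $W$ in (b) is due to Steinberg [St]. Over $\mathbf C$, the description of closure relations by convolution is due to Hinich and Joseph [HJ].

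We do not obtain a deformation of $(\mu_w)$ to the Hecke algebra, a combinatorial rule for the structure constants, or a case-free proof of [L1, 3.2].

## 1. Cycles on the Steinberg variety

**1.1.** Let $f:M\to S$ be a morphism to a smooth irreducible variety, with all fibres of dimension $\le n$. A *relative cycle* is a cycle on $M$ of dimension $n+\dim S$. Its components dominate $S$, so it is determined by its restriction over any dense open subset of $S$.

Let $S'\subset S$ be smooth, closed and irreducible. The refined Gysin map sends a relative cycle $\sigma$ to a relative cycle $\sigma|_{S'}$ on $f^{-1}(S')$. There is no rational equivalence in this dimension. We use the following properties [F, Ch. 6 and 7.1].

(a) The operation is linear, local on $M$, and transitive in $S'$. It commutes with products and with smooth pullback.

(b) If $V$ is irreducible, then $[V]|_{S'}$ is a combination, with positive coefficients, of all the components of $V\cap f^{-1}(S')$. A coefficient is $1$ if $V\to S$ is smooth at the generic point of that component.

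**1.2.** Fix opposite Borel subgroups $B^\pm=TU^\pm$, and put $N=\dim\mathcal B$. For a subgroup $H\subset G$, the bold letter $\mathbf H$ denotes $H$ in the group case and $\operatorname{Lie}H$ in the Lie algebra case. Let $o\in\mathbf T$ be the neutral element. The adjoint action is written $g\cdot\xi$.

Let $\mathbf T'\subset\mathbf T$ be the open set where no root is trivial. It is dense because $G$ is adjoint [L1, 2.2]. Put
$$X=\{(\xi,B)\in\mathbf G\times\mathcal B;\ \xi\in\mathbf B\}.$$
Let $\pi:X\to\mathbf G$ be the projection and $\nu:X\to\mathbf T$ the canonical map. Put $X_o=\nu^{-1}(o)$.

The map $(gT,t)\mapsto(g\cdot t,\,gB^+g^{-1})$ identifies $G/T\times\mathbf T'$ with $\nu^{-1}(\mathbf T')$. The group $W$ acts on this variety on the right by
$$(gT,t)y=(g\dot yT,\ y^{-1}t).$$
This action commutes with $G$ and preserves $\pi$.

**1.3.** Let $\hat Z=X\times_{\mathbf G}X$, mapped to $\mathbf T$ by $\nu$ on the first factor. Consider the part of $\hat Z$ where the two Borel subgroups are in relative position $y$. It is smooth over $\mathbf T$, with irreducible fibres of dimension $2N$. Let $\hat Z_y$ be its closure.

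Over $\mathbf T'$, the variety $\hat Z_y$ is the graph of the action of $y$. Hence $\nu(\omega')=y^{-1}\nu(\omega)$ for all $(\omega,\omega')\in\hat Z_y$.

The fibre of $\hat Z$ at $o$ is $Z$. Let $Z_w$ be the closure of the part of $Z$ in relative position $w$. By 1.1,
$$\Lambda_y:=[\hat Z_y]|_o=\sum_{w\le y}n_{w,y}[Z_w],\qquad n_{w,y}\in\mathbf N,\quad n_{y,y}=1 .$$
Using $\nu$ on the second factor gives the same cycle, since the two maps on $\hat Z_y$ differ by an automorphism of $\mathbf T$ fixing $o$.

We have two symmetries:
$$n_{w,y}=n_{w^{-1},y^{-1}}=n_{w_0ww_0,\,w_0yw_0}.\tag{a}$$
The first comes from exchanging the factors of $\hat Z$. The second comes from an automorphism of $G$ that inverts $T$. Such an automorphism acts on relative positions as conjugation by $w_0$ [L1, 2.6].

**1.4.** We identify $\mathbf ZW$ with the group of $2N$-dimensional cycles on $Z$ by $y\mapsto\Lambda_y$. Let $(\ ,\ )$ be the pairing in which $W$ is orthonormal. The basis dual to $([Z_w])$ is $\zeta_w=\sum_yn_{w,y}\,y$. Thus
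$$\mu_w=w_0\zeta_{w_0w}=\sum_{y\le w}n_{w_0w,\,w_0y}\;y ,\qquad \mu_1=1 .$$
Let $h\mapsto h^\flat$ be the antiautomorphism of $\mathbf ZW$ given by $y\mapsto y^{-1}$. From 1.3(a) we get
$$\zeta_w^\flat=\zeta_{w^{-1}},\qquad \mu_w^\flat=\mu_{w^{-1}},\qquad \zeta_w=w_0\mu_{w_0w}=\mu_{ww_0}w_0 .\tag{a}$$

**1.5.** Let $\hat Y^\pm=\pi^{-1}(\mathbf B^\pm)$ and $Y^\pm=\hat Y^\pm\cap X_o$. Let $\hat Y^\pm_x$ and $Y^\pm_x$ be the closures of their parts over the cell $U^\pm\dot xB^+/B^+$. The fibres of $\nu:\hat Y^\pm\to\mathbf T$ have dimension $N$, and the $Y^\pm_x$ are the irreducible components of $Y^\pm$. Over $\mathbf T'$ we have
$$\hat Y^\pm_x=(U^\pm\dot xT/T)\times\mathbf T'.\tag{a}$$
Indeed, the right side is closed, irreducible, contained in the left side, and of the same dimension.

Projection to the first Borel subgroup is a locally trivial fibration $\hat Z\to\mathcal B$, with fibre $\hat Y^\pm$ over $B^\pm$. It restricts to a fibration of $\hat Z_y$, with fibre $\hat Y^+_y$ over $B^+$ and fibre $\hat Y^-_{w_0y}$ over $B^-$. The same holds for $Z_w$. Therefore
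$$\lambda^+_x:=[\hat Y^+_x]|_o=\sum_an_{a,x}[Y^+_a],\qquad \lambda^-_x:=[\hat Y^-_x]|_o=\sum_bn_{w_0b,\,w_0x}[Y^-_b].\tag{b}$$

## 2. A degeneration

**2.1.** We begin with an observation.

(a) *Let $k^*$ act on an affine variety $A$. Suppose that $(0,\alpha,\alpha')$ lies in the closure of $\{(z,\beta,z\beta);\ z\in k^*,\ \beta\in A\}$ in $k\times A\times A$. Then $\lim_{z\to0}z\alpha$ and $\lim_{z\to\infty}z\alpha'$ exist and are equal.*

Let $\varphi$ be a regular function with $\varphi(z\beta)=z^m\varphi(\beta)$. On the closure we have $\varphi(\alpha')=z^m\varphi(\alpha)$ if $m\ge0$, and $\varphi(\alpha)=z^{-m}\varphi(\alpha')$ if $m\le0$. Put $z=0$. Then functions of negative weight vanish at $\alpha$, functions of positive weight vanish at $\alpha'$, and functions of weight zero agree at the two points. This proves (a).

Choose $\gamma:k^*\to T$ pairing positively with all roots of $U^+$. For a closed subvariety $V\subset\hat Z$, let $\tilde V$ be the closure in $k\times X\times X$ of
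$$\{(z,\omega,\gamma(z)\omega');\ z\in k^*,\ (\omega,\omega')\in V\}.$$
Let $M_y$ be this variety for $V=\hat Z_y$. We map it to $k\times\mathbf T$ by $(z,\nu(\omega))$.

An element $\xi\in\mathbf G$ lies in $\mathbf B^+$ (resp. $\mathbf B^-$) exactly when $\gamma(z)\cdot\xi$ has a limit as $z\to0$ (resp. $z\to\infty$). By (a), the fibre of $M_y$ at $(0,t)$ is therefore contained in
$$\big(\hat Y^+\cap\nu^{-1}(t)\big)\times\big(\hat Y^-\cap\nu^{-1}(y^{-1}t)\big).$$
So all fibres of $M_y\to k\times\mathbf T$ have dimension $\le2N$, and $[M_y]$ is a relative cycle.

Similarly, the fibre of $\tilde Z_w$ at $z=0$ lies in $Y^+\times Y^-$. By 1.1(b),
$$[\tilde Z_w]|_{z=0}=\sum_{a,b}c^w_{a,b}\,[Y_a^+\times Y_b^-],\qquad c^w_{a,b}\in\mathbf N .\tag{b}$$

**Lemma 2.2.** *For $y\in W$ we have*
$$[M_y]|_{(0,o)}=\sum_{x\in W}\lambda^+_x\times\lambda^-_{xy}.$$

Let $D$ be the closure of $\{(z,\alpha,\gamma(z)\alpha);\ z\in k^*\}$ in $k\times G/T\times G/T$. We first compute the fibre of $D$ at $z=0$.

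The variety $G/T$ is affine. Its $\gamma$-fixed points are the $\dot xT$, $x\in W$. Each has a $\gamma$-stable open neighbourhood
$$\Omega_x=U^+U^-\dot xT/T\cong U^+\times U^-,$$
on which $\gamma$ acts by conjugation in each factor. If $(0,\alpha,\alpha')\in D$, then by 2.1(a) the two limits equal the same point $\dot xT$. Hence $\alpha,\alpha'\in\Omega_x$.

For $u\in U^+$ and $v\in U^-$ put $u_z=\gamma(z)u\gamma(z)^{-1}$ and $v_z=\gamma(z)^{-1}v\gamma(z)$. These expressions extend regularly to $z=0$, with $u_0=v_0=1$. In the chart $k\times\Omega_x\times\Omega_x$, the variety $D$ is the image of the closed embedding
$$k\times U^+\times U^-\ni(z,u,v)\longmapsto\big(z,\,(u,v_z),\,(u_z,v)\big).$$
So $D$ is smooth over $k$, and its fibre at $0$ is
$$\bigsqcup_{x\in W}\,(U^+\dot xT/T)\times(U^-\dot xT/T).$$

Over $\mathbf T'$, the variety $M_y$ is the image of $D\times\mathbf T'$ under the embedding
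$$(z,\alpha,\alpha',t)\mapsto\big(z,\,(\alpha,t),\,(\alpha',t)y\big).$$
Put $\mathbf T_y=\{(t,y^{-1}t)\}\subset\mathbf T\times\mathbf T$. By 1.5(a), the equality
$$[M_y]|_{z=0}=\sum_x\big([\hat Y^+_x]\times[\hat Y^-_{xy}]\big)\big|_{\mathbf T_y}$$
holds over $\mathbf T'$. Both sides are relative cycles over $\mathbf T$, so it holds everywhere. Restricting to $o$ and using 1.1(a) proves the lemma.

**Theorem 2.3.** *For all $a,b\in W$,*
$$\mu_{w_0a^{-1}}\,\mu_b=\sum_{w\in W}c^w_{a,b}\,\mu_{w_0w}.$$
*In particular, the structure constants of $\mathbf ZW$ in the basis $(\mu_w)$ are nonnegative integers.*

We compute $[M_y]|_{(0,o)}$ in the other order. The cycle $[M_y]|_{k\times\{o\}}$ is a relative cycle over $k$. Over $k^*$ it is the translate of $k^*\times\Lambda_y$ by $\gamma$. Hence it equals $\sum_wn_{w,y}[\tilde Z_w]$.

Restrict this cycle to $z=0$ and compare with Lemma 2.2. By 2.1(b) and 1.5(b), the coefficient of $[Y^+_a\times Y^-_b]$ gives
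$$\sum_wn_{w,y}\,c^w_{a,b}=\sum_xn_{a,x}\,n_{w_0b,\,w_0xy}.$$
The left side is the coefficient of $y$ in $\sum_wc^w_{a,b}\zeta_w$. The right side is the coefficient of $y$ in $\zeta_a^\flat\mu_b$. Since $y$ is arbitrary,
$$\zeta_{a^{-1}}\,\mu_b=\sum_wc^w_{a,b}\,\zeta_w .$$
Multiplying on the left by $w_0$ proves the theorem.

**2.4.** Let $\mathcal P\subset\mathbf RW$ be the cone spanned by the $\mu_w$. Let $\mathcal E\subset\mathbf RW$ be the cone of effective cycles, spanned by the $[Z_w]$.

**Corollary 2.5.** *For $h\in\mathbf RW$, the conditions $h\in\mathcal P$, $\ h\mathcal E\subset\mathcal E$ and $\mathcal Eh\subset\mathcal E$ are equivalent.*

By 1.4(a), the cone dual to $\mathcal E$ is $\mathcal Pw_0=w_0\mathcal P$, and $\mathcal P^\flat=\mathcal P$. Left multiplication by $h$ is adjoint to left multiplication by $h^\flat$. So $h\mathcal E\subset\mathcal E$ is equivalent to $h^\flat\mathcal P\subset\mathcal P$.

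This last condition implies $h\in\mathcal P$, because $1\in\mathcal P$. It follows from $h\in\mathcal P$ by Theorem 2.3. Right multiplication is treated in the same way.

## 3. Cells and Springer's representations

**3.1.** We recall the facts from Springer's theory that we need. The variety $\mathcal N=\pi(X_o)$ is a finite union of $G$-orbits. For $u$ in an orbit $\mathcal O$, the fibre $\mathcal B_u=\pi^{-1}(u)$ has pure dimension
$$d(\mathcal O)=N-\tfrac12\dim\mathcal O ;$$
see [S], [HS]. Let $V_u$ be the $\mathbf Q$-vector space on the irreducible components of $\mathcal B_u$. It carries commuting actions of $W$ and of the component group $A$ of the stabilizer of $u$. The group $A$ permutes the components.

(a) The product of $\mathbf ZW$ is convolution of cycles on $Z$.

(b) Let $C\subset\mathcal N$ be closed and $G$-stable. The cycles lying over $C$ span a two-sided ideal $\mathcal J_C$ of $\mathbf QW$. If $\mathcal O$ is open in $C$, then
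$$\mathcal J_C/\mathcal J_{C-\mathcal O}\cong(V_u\otimes V_u)^A$$
as a bimodule. The components of $Z$ with image $\overline{\mathcal O}$ correspond to the $A$-orbits on pairs of components of $\mathcal B_u$. Each is sent to a positive multiple of the corresponding orbit sum.

(c) The module $E_{\mathcal O}=V_u^A$ is irreducible, and $\mathcal O\mapsto E_{\mathcal O}$ is injective. Its image is $\mathfrak S_G$ (resp. $\mathfrak S_{\mathfrak g}$).

(d) For an irreducible representation $E$, let $b_E$ be the least $i$ such that $E$ occurs in $H^{2i}(\mathcal B)$. If $E$ occurs in $V_u$, then $b_E\ge d(\mathcal O)$, with equality exactly when $E=E_{\mathcal O}$.

For $k=\mathbf C$ see [KL], [CG, 3.4–3.5] and [BM]. In general one uses the complex $K=\pi_*\bar{\mathbf Q}_l$, which is decomposed in every characteristic in [L1, 2.2–2.3].

The top Borel–Moore homology of $Z$ is $\operatorname{End}(K|_{\mathcal N})$, as in [CG, 8.6]. The cycles $\hat Z_y$ give the action of $W$ on $K$, and the $\Lambda_y$ give its restriction to $\mathcal N$. This yields (a)–(c).

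For (d), take the stalk of this decomposition at $o$. The summand attached to $(\mathcal O,\mathcal L)$ starts in degree $2d(\mathcal O)$. Its stalk in that degree is detected by the restriction maps $H^{2d(\mathcal O)}(\mathcal B)\to H^{2d(\mathcal O)}(\mathcal B_u)$. Their images are $A$-invariant, so this stalk is nonzero only for trivial $\mathcal L$.

**3.2.** The orbit $\{o\}$ gives the sign representation, so $[Z_{w_0}]=\sum_y\operatorname{sgn}(w_0y)\,y$. Hence $\operatorname{sgn}(\mu_w)=0$ for $w\ne1$. In particular $\mu_s=1+s$ for a simple reflection $s$.

The dense orbit gives the unit representation, so $n_{1,y}=1$ for all $y$. In particular $[Z_s]=s-1$.

For $w\in W$, let $\mathcal V_w=\pi(Y_w^-)$. It is the closure of $B^-\cdot(\mathbf U^-\cap\dot w\cdot\mathbf U^+)$. Let $\mathcal O_w$ be the dense orbit in $G\cdot\mathcal V_w$. Every orbit arises in this way, by 3.1(b). The first projection of $Z_{w_0w}$ to $X_o$ is $G\times^{B^-}\mathcal V_w$.

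**Proposition 3.3.**

(a) *The element $\mu_{w'}$ occurs in some element of $\mu_w\mathbf ZW$ if and only if $\mathcal V_w\subset\mathcal V_{w'}$.*

(b) *The element $\mu_{w'}$ occurs in some element of $\mathbf ZW\mu_w\mathbf ZW$ if and only if $\mathcal O_w\subset\overline{\mathcal O}_{w'}$.*

*In particular, the two-sided cells of the basis $(\mu_w)$ are the fibres of $w\mapsto\mathcal O_w$.*

We prove (a). Put $Z'=Z_{w_0w'}$. By duality, the coefficient of $\mu_{w'}$ in $\mu_wh$ is the multiplicity of $Z_{w_0w}$ in $[Z']h^\flat$.

Let $I$ be the set of components that occur in $[Z']h$ for some $h$, and let $F$ be their union. Let $\mathrm{pr}_1:Z\to X_o$ be the first projection. It suffices to show that
$$F=\mathrm{pr}_1^{-1}\,\mathrm{pr}_1(Z').$$
The inclusion $\subset$ follows from 3.1(a).

For the converse, note that every member of $I$ occurs in one of the effective cycles $[Z']\mu_x$. By Corollary 2.5 there is no cancellation in $[Z']\mu_x\mu_{x'}$. So if $Z_b\in I$, every component occurring in an element of $[Z_b]\mathbf ZW$ also belongs to $I$.

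Fix a simple reflection $s$. Let $D_s\subset X_o$ be the smooth divisor of pairs $(u,B)$ such that $u$ lies in the unipotent radical (resp. nilradical) of the parabolic $P\supset B$ of type $s$. The map $q:(u,B)\mapsto(u,P)$ is a $\mathbf P^1$-bundle. We call its fibres *$s$-lines*. Right convolution with $[Z_s]$ consists in intersecting with $D_s$ in the second factor and then applying $q^*q_*$.

We claim that $F$ is stable under moving the second point along an $s$-line. Let $Z_b\in I$.

Suppose first that $Z_b\subset X_o\times D_s$. Its saturation by $s$-lines is irreducible and contained in $Z$. So it equals $Z_b$.

Otherwise $Z_b$ meets $X_o\times D_s$ in an effective Cartier divisor. Each component of this divisor is either already saturated, or has a saturation of dimension $2N$. In the second case the saturation occurs in $[Z_b][Z_s]$ with positive coefficient, and so belongs to $I$. This proves the claim.

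Finally, any two points $B,B'$ of $\mathcal B_u$ are joined by a chain of such lines. Indeed, every member of a minimal gallery from $B$ to $B'$ contains $u$. Moreover, if two distinct Borel subgroups of a minimal parabolic contain $u$, then $u$ lies in its unipotent radical (resp. nilradical). This proves (a).

For (b), apply the same argument on both sides. The union obtained is the full inverse image of $\overline{\mathcal O}_{w'}$ in $Z$.

**Proposition 3.4.** *Let $u\in\mathcal O$.*

(a) *Each $\mu_w$ acts on $V_u$ by a nonnegative matrix in the basis of components.*

(b) *Let $h=\sum h_w\mu_w$ with all $h_w>0$. Then all entries of the matrix of $h$ on $V_u$ are positive. Among the irreducible constituents of $V_u$, the representation $E_{\mathcal O}$ is the only one on which $h$ has an eigenvalue of maximal modulus.*

We prove (a). Let $\Gamma$ be a component of $\mathcal B_u$, with stabilizer $A_\Gamma$, and put
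$$\Sigma=\sum_{a\in A}a\Gamma\otimes a\Gamma .$$
By 3.1(b) and Corollary 2.5, $\mu_w\Sigma$ has nonnegative coefficients. Its part with second factor $\Gamma$ is $|A_\Gamma|\,(\mu_w\Gamma)\otimes\Gamma$. This proves (a).

We prove (b). Let $\Gamma'$ be another component. The components of $Z$ attached to $(\Gamma,\Gamma)$ and $(\Gamma',\Gamma)$ have the same second projection to $X_o$. By the left-hand version of the proof of 3.3(a), $\Gamma'\otimes\Gamma$ occurs in $\mu_w\Sigma$ for some $w$. So $\Gamma'$ occurs in $\mu_w\Gamma$, and the matrix of $h$ is positive.

By the Perron–Frobenius theorem, $h$ has a unique eigenvalue of maximal modulus. This eigenvalue is simple and has a positive eigenvector. Since $A$ commutes with $h$ and permutes the basis, it fixes this eigenvector. So the eigenvector lies in $E_{\mathcal O}\otimes\mathbf R$. This proves (b).

By 3.1(b), the module carried by the two-sided cell of $\mathcal O$ has the same irreducible constituents as $V_u$. Thus $E_{\mathcal O}$ is the special representation of that cell in the sense of [KM].

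**Proposition 3.5.** *Let $(v_i)$ be the basis of $E=E_{\mathcal O}$ formed by the sums over the $A$-orbits of components. Let $\langle\ ,\ \rangle$ be a positive definite $W$-invariant form on $E$, and let $(v_i^*)$ be the dual basis. Then*
$$\langle v_i^*,v_j^*\rangle\ge0\qquad\text{for all }i,j.$$
*Moreover, one of $w_0$ and $-w_0$ permutes the rays $\mathbf Q_{>0}v_i$.*

Compose the map in 3.1(b) with averaging over $A\times A$. This gives a surjection of bimodules
$$\kappa:\mathcal J_{\overline{\mathcal O}}\to E\otimes E .$$
Each component of $Z$ in the source is sent to $0$ or to a positive multiple of some $v_i\otimes v_j$. So the coefficient of $v_i\otimes v_j$ in $\kappa(\sigma)$ equals $(\zeta_{ij},\sigma)$, where $\zeta_{ij}$ is a nonnegative combination of the $\zeta_w$.

Let $\rho$ denote the action of $\mathbf QW$ on $E$. Identify $E\otimes E$ with $\operatorname{End}E$ by means of the form. The ideal $\mathcal J_{\overline{\mathcal O}}$ contains the simple factor of $\mathbf QW$ attached to $E$. On that factor, $\kappa$ is a nonzero multiple of $\rho$, by Schur's lemma.

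For $\sigma$ in that factor and any $\zeta\in\mathbf QW$, Plancherel's formula gives
$$(\zeta,\sigma)=\frac{\dim E}{|W|}\operatorname{tr}\big(\rho(\zeta^\flat)\rho(\sigma)\big).$$
Hence there is $\epsilon\ne0$, independent of $i$ and $j$, such that
$$\rho(\zeta_{ij})v=\epsilon\,\langle v_j^*,v\rangle\,v_i^*\qquad(v\in E).$$

Now $\zeta_{ij}w_0\in\mathcal P$. By 3.4(a), the vector $\epsilon\langle v_j^*,w_0v_l\rangle v_i^*$ therefore has nonnegative coordinates for all $i,j,l$.

The $i$-th coordinate of $v_i^*$ is $\langle v_i^*,v_i^*\rangle>0$. So all the numbers $\epsilon\langle v_j^*,w_0v_l\rangle$ are nonnegative. They are the matrix entries of $\epsilon w_0$, and at least one of them is nonzero. It follows that $v_i^*$ has nonnegative coordinates. These coordinates are the numbers $\langle v_i^*,v_j^*\rangle$.

Finally, $\operatorname{sign}(\epsilon)w_0$ is an involution with a nonnegative matrix. Such a matrix is monomial. This completes the proof.

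**3.6.** In type $E_6$ the basis $(\mu_w)$ has $21$ two-sided cells. The Kazhdan–Lusztig basis has $17$. The $p$-canonical bases for $p=2,3,5,7$ have $20,18,17,17$ respectively [EJ]. In type $E_8$ we obtain $70$ two-sided cells in characteristic $0$. In characteristic $2$ we obtain $74$ for $G$ and $76$ for $\mathfrak g$.

## 4. Lagrangian cycles

**4.1.** In this section $k=\mathbf C$ and we are in the Lie algebra case, so that $X_o=T^*\mathcal B$. Let $F$ be a smooth irreducible $G$-variety. Let $\mathcal L(F)$ be the free abelian group on the irreducible $G$-stable conic Lagrangian subvarieties of $T^*F\times X_o$.

On each such subvariety, the sum of the two moment maps vanishes. So the projections needed for convolution with cycles on $Z$ are proper. The composite of isotropic correspondences is isotropic. Hence convolution makes $\mathcal L(F)$ a right $\mathbf ZW$-module [CG, 2.7].

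Let $r$ be convolution with the cotangent fibre $[Y_1^+]$, that is, restriction to $F\times\{B^+\}$. Since $F\times\mathcal B=G\times^{B^+}F$, the map $r$ identifies $\mathcal L(F)$ with the group of $B^+$-stable conic Lagrangian cycles on $T^*F$. It matches irreducible cycles with irreducible cycles.

**Theorem 4.2.** *If $L\in\mathcal L(F)$ is effective, then $L\mu_w$ is effective for every $w\in W$.*

Let $L_z$ be the translate of $L$ by $(1,\gamma(z))$. It is the convolution of $L$ with the fibre of $\tilde Z_1$ at $z$. Its limit $L_0$ as $z\to0$ is effective, by 1.1(b).

Let $Q\subset T^*F$ be the set-theoretic composite of the support of $L$ with $Y^+$. This set is the fibre over $B^+$ of the $G$-stable isotropic variety $\operatorname{supp}(L)\circ Z$. So $\dim Q\le\dim F$. The cycle $L_0$ is supported on $Q\times Y^-$. Therefore it is determined by its class in the Borel–Moore homology of that variety.

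By Lemma 2.2 with $y=1$, and the proof of 2.3,
$$[\tilde Z_1]|_{z=0}=\sum_x\lambda_x^+\times\lambda_x^-.$$
Specialization commutes with convolution [CG, 2.7.23], and $\lambda_x^+=\Lambda_{x^{-1}}*[Y_1^+]$. Using 1.5(b), we obtain
$$L_0=\sum_x r(Lx^{-1})\times\lambda^-_x=\sum_b r(L\mu_b^\flat)\times[Y_b^-].$$
Since $L_0$ is effective, so is each $r(L\mu_b^\flat)$. Hence each $L\mu_{b^{-1}}$ is effective. This proves the theorem.

**4.3.** Take $F=G/H$, where $H$ is a subgroup with finitely many orbits on $\mathcal B$. Then $\mathcal L(F)$ has a basis given by the conormal varieties of these orbits, and every $\mu_w$ acts on it by a nonnegative matrix. For a symmetric subgroup $H$, this is the module in which the characteristic cycles of Harish-Chandra modules lie.

## 5. Unipotent classes and nilpotent orbits

**5.1.** We return to an arbitrary field $k$. Superscripts $G$ and $\mathfrak g$ distinguish the two cases. In [L1, 3.3], Lusztig defines an injective map $\tau$ from unipotent classes to nilpotent orbits by
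$$E^{\mathfrak g}_{\tau(\mathcal O)}=E^G_{\mathcal O}.$$
He deduces its existence from the explicit descriptions of $\mathfrak S_G$ and $\mathfrak S_{\mathfrak g}$. The following argument does not use those descriptions.

**Proposition 5.2.**

(a) *For every $w\in W$ we have $\mu^{\mathfrak g}_w\in\sum_{x\le w}\mathbf N\,\mu_x^G$.*

(b) *For a unipotent class $\mathcal O$, the tangent cone of $\overline{\mathcal O}$ at $1$ is, as a set, the closure of a single nilpotent orbit. This orbit is $\tau(\mathcal O)$. In particular, $\tau$ preserves the closure order.*

We prove (a). For a smooth subgroup $H\subset G$, let $\mathcal D(H)\to k$ be the deformation to the normal cone of $1\in H$. It is smooth, equals $k^*\times H$ over $k^*$, and has fibre $\operatorname{Lie}H$ at $0$.

Carry out 1.2 and 1.3 over the line $k$, with $\mathcal D(H)$ in place of $\mathbf H$. We obtain a family of varieties $\hat Z$ over $\mathcal D(T)$, with all fibres of dimension $2N$.

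The regular elements of the fibres of $\mathcal D(T)\to k$ form an open set. It is defined by the nonvanishing of the functions $(\alpha-1)/z$, for all roots $\alpha$. Over this open set, the family $\hat Z_y$ is again the graph of $y$. It is smooth over the base and disjoint from the other graphs. So the relative cycle $[\hat Z_y]$ restricts to $[\hat Z_y^G]$ at each $z\ne0$, and to $[\hat Z_y^{\mathfrak g}]$ at $z=0$.

Now restrict to the neutral section of $\mathcal D(T)$ and use 1.1(a). We find that $\Lambda_y^G$ specializes to $\Lambda_y^{\mathfrak g}$. Thus specialization of cycles is the identity map of $\mathbf ZW$. It preserves effective cycles, so
$$\mathcal E^G\subset\mathcal E^{\mathfrak g}.$$
Passing to dual cones gives (a). The coefficients are integers, and vanish unless $x\le w$, by unitriangularity.

We prove (b). Choose a component of $Z^G$ with image $\overline{\mathcal O}$, and let $\sigma\in\mathbf ZW$ be its class. Regard $\sigma$ as an effective cycle on $Z^{\mathfrak g}$.

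The projection of our family to $\mathcal D(G)$ is proper. By 1.1(b), the support of $\sigma$ therefore maps onto the tangent cone $C$ of $\overline{\mathcal O}$. This cone is $G$-stable, consists of nilpotent elements, and has pure dimension $\dim\mathcal O$. So each of its components is the closure of an orbit $\mathcal O'$ with $d(\mathcal O')=d(\mathcal O)$.

Apply 3.1(b) to $C$ and $\mathcal O'$, and average over $A\times A$. Since $\sigma$ is effective and has a component over $\overline{\mathcal O'}$, its image in $E^{\mathfrak g}_{\mathcal O'}\otimes E^{\mathfrak g}_{\mathcal O'}$ is nonzero. So $\sigma$ acts nontrivially on $E^{\mathfrak g}_{\mathcal O'}$.

On the other hand, $\sigma\in\mathcal J^G_{\overline{\mathcal O}}$. Hence $E^{\mathfrak g}_{\mathcal O'}$ occurs in $V_u$ for some unipotent $u\in\overline{\mathcal O}$. Its $b$-invariant is $d(\mathcal O')=d(\mathcal O)$. By 3.1(d), this forces
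$$E^{\mathfrak g}_{\mathcal O'}=E^G_{\mathcal O}.$$
By 3.1(c), the orbit $\mathcal O'$ is therefore unique, and it equals $\tau(\mathcal O)$. Passage to the tangent cone preserves inclusions. This completes the proof.
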